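\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\bg}{\boldsymbol\gamma}
\newcommand{\bb}{\boldsymbol\beta}
\newcommand{\bD}{\mathbf D}

\title{Guth--Katz bounds for tubes and Furstenberg sets in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a sharp incidence estimate for tubes in $\R^3$ that do not concentrate in planks. We apply it to prove the three-dimensional Furstenberg set conjecture for $s\le\frac12$: a set that meets a line in every direction in dimension at least $s$ has Hausdorff dimension at least $1+2s$.
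\end{abstract}
\maketitle

\section{Introduction}

We write lines in $\R^3$ as $\ell=\{(x,c+x\theta):x\in\R\}$, with $\theta,c\in\R^2$. A $\delta$-tube is the $\delta$-neighborhood of the part $|x|\le1$ of a line with $(\theta,c)\in[-1,1]^4$. The parameters of the tubes in a collection are always $\delta$-separated. A $d_1\times d_2$ \emph{plank} is a set of lines of the form
\[
\{(\theta,c):\ \theta\in\theta_0+R,\ c\in c_0+R\},
\]
where $R\subset\R^2$ is a rectangle of any orientation, centered at the origin, with sides $d_1\ge d_2$. Up to constants, these are the lines that run the length of a $1\times d_1\times d_2$ box. A collection $Y$ of $\delta$-cubes is a $(\delta,s,C)$-set if each ball of radius $r\ge\delta$ meets at most $Cr^s|Y|$ of them.

Our main result is the following.

\begin{theorem}\label{main}
Let $0<2s\le t\le1$. For each $\epsilon>0$ there is $\upsilon>0$ such that the following holds for all small enough $\delta$. Let $\cT$ be a nonempty collection of $\delta$-tubes such that each $d_1\times d_2$ plank with $\delta\le d_2\le d_1\le1$ contains at most $\delta^{-\upsilon}(d_1d_2)^t|\cT|$ of them. For each $T\in\cT$, let $Y(T)$ be a $(\delta,s,\delta^{-\upsilon})$-set of at least $M\ge1$ grid $\delta$-cubes meeting $T$. Then
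\begin{equation}\label{maineq}
\Big|\bigcup_{T\in\cT}Y(T)\Big|\ge\delta^{-s-t+\epsilon}M .
\end{equation}
\end{theorem}

Guth and Katz \cite{GK} proved that $N$ lines in $\R^3$, with at most $N^{1/2}$ in any plane, have $O(N^{3/2}r^{-2})$ points of multiplicity $r$ when $3\le r\le N^{1/2}$. Theorem \ref{main} is a version of this for tubes. Indeed, suppose $|\cT|\sim\delta^{-2t}$ and $|Y(T)|\sim M\sim\delta^{-s}$, and let $r$ be the average multiplicity of a cube in the union. Then \eqref{maineq} says that the union has at most $\delta^{-O(\epsilon)}|\cT|^{3/2}r^{-2}$ cubes. In the plane, bounds for tubes with the Szemer\'edi--Trotter exponents were obtained by Ren and Wang \cite{RW} and, under packing conditions, by Demeter and Wang \cite{DW}.

A set $F\subset\R^n$ is an \emph{$s$-Furstenberg set} if for each direction there is a line $\ell$ in that direction with $\dim_H(F\cap\ell)\ge s$. The Furstenberg set conjecture predicts that
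\[
\dim_HF\ge\frac{n-1}2+\frac{n+1}2\,s,\qquad 0<s\le1 ;
\]
see \cite{W99} for $n=2$ and \cite{Zh}, \cite{WW} for higher dimensions. The case $n=2$ is the theorem of Ren and Wang, which builds on work of Orponen and Shmerkin \cite{OS2}. The case $s=1$ contains the Kakeya conjecture, proved for $n=3$ by Wang and Zahl \cite{WZ}. Theorem \ref{main} with $t=1$ settles half of the range of $s$ in $\R^3$.

\begin{theorem}\label{furst}
Let $F\subset\R^3$ be an $s$-Furstenberg set. If $0<s\le\frac12$, then
\[
\dim_HF\ge1+2s,
\]
and this is sharp. If $\frac12<s\le1$, then $\dim_HF\ge\frac32+s$.
\end{theorem}

No regularity is assumed of $F$, of the family of lines, or of the sets $F\cap\ell$.

We compare this with earlier results. The bound $1+s$ follows from \cite{He}. Wolff's hairbrush argument \cite{W95}, in the form given by Wang and Wu \cite{WW}, yields $\frac{3+7s}4$. The Kakeya maximal inequality in $\R^3$ yields $3s$. At $s=\frac12$ the best of these is $\frac{13}8$, while the true value is $2$. The recent sharp estimates in higher dimensions address other problems. The papers \cite{CS} and \cite{Nie} concern hyperplanes, and \cite{CSWZ} assumes that the directions through each point are spread out at most scales.

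The exponent in \eqref{maineq} is sharp for all admissible $s,t$. Let $m=\frac{t-s}2$. Take all lines with $\theta\in\delta^m\Z^2\cap[0,1]^2$ and $c\in\delta^{s+m}\Z^2\cap[0,1]^2$, and let $Y(T)$ consist of the cubes over $x\in\delta^s\Z$. Counting one coordinate of $\theta$ and $c$ at a time verifies the plank condition. The marked points lie in $\delta^s\Z\times\delta^{s+m}\Z^2$, so there are $O(\delta^{-2s-t})$ of them. An example for Theorem \ref{furst} is in Section \ref{secF}.

We do not prove the conjecture for $\frac12<s<1$. The value $\frac12$ is a natural threshold. Inequality \eqref{maineq} with $t=1$ and any single $s>\frac12$ would improve on Wolff's bound $\frac52$ for Kakeya sets, and the full range would imply the Kakeya conjecture in $\R^3$. Our proof does not use \cite{WZ}. Its only deep input is the planar estimate.

\begin{theorem}[{\cite[Theorem 4.1]{RW}}]\label{RW}
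Let $\sigma\in(0,1]$, $\tau\in(0,2]$ and $\epsilon>0$. There is $\upsilon>0$ such that the following holds for small $\delta$. Let $\mathcal P$ be a $(\delta,\tau,\delta^{-\upsilon})$-set of $\delta$-squares in $[0,1]^2$. For each $p\in\mathcal P$ let $\cT(p)$ be a $(\delta,\sigma,\delta^{-\upsilon})$-set of $\sim M$ planar $\delta$-tubes meeting $p$. Then
\[
\Big|\bigcup_p\cT(p)\Big|\ge\delta^{-\min\{\tau,\frac{\sigma+\tau}2,1\}+\epsilon}M .
\]
\end{theorem}

\noindent\textbf{Strategy:} We choose an incident pair (point, line) at random and bound its mutual information from below by $s+t$. Section \ref{secP} sets up the entropy formalism.

In Section \ref{secA} we show that local incidence estimates can be added, one for each thickness and each of the two coordinates transverse to the tubes. The length of the box in which a local estimate is made may be chosen freely for each thickness. When all boxes are squares in the plane, this is the multi-scale inequality of \cite{OS}. Rectangles of varying shape also appear in \cite{CPZ}. The free choice of length turns Theorem \ref{RW} into a statement about sumsets of scales, which we estimate in Section \ref{secS}.

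In Section \ref{secK} we pass to an extremal plank, in the spirit of the factoring by convex sets in \cite{WZ}. Inside it, two lines through a point span a plane that turns as the point moves along one of the lines.

Section \ref{secM} contains the main argument. Each transverse coordinate has to contribute its share of the entropy of the directions through a point, and an additional amount $s$. For the coordinate along the plane, this amount comes from the second line. The normal coordinate is harder, because the lines through each point may be coplanar, as in \cite{KLT}. In that case the turning of the plane converts directions at one point into normal displacements at another. This yields $t-s$, and it is the only place where we need $t\ge2s$.

\medskip
\noindent\textbf{Notation:} Apart from the limits indicated explicitly, $o(1)$ tends to zero with $\delta$. For $u\ge0$, $[z]_u$ is the vector $z$ with each coordinate rounded down to $\delta^u\Z$. For $u<0$ we set $[z]_u=[z]_0$. For $\mathbf u=(u_1,u_2)$ we write $[z]_{\mathbf u}=([z_1]_{u_1},[z_2]_{u_2})$. Inequalities between vectors are coordinatewise, and so is the subtraction of a scalar from a vector. The standard basis vectors are $e_\rho$.

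\section{Preliminaries}\label{secP}

We work along a sequence $\delta\to0$, with one finite probability space for each $\delta$. An \emph{observable} is a random variable $Z$ (one for each $\delta$) with at most $\delta^{-O(1)}$ values. It has \emph{entropy} $h(Z)$ if it takes at most $\delta^{-h(Z)-o(1)}$ values, each with probability at most $\delta^{h(Z)-o(1)}$. It is \emph{uniform} if moreover each value has probability $\delta^{h(Z)+o(1)}$.

A \emph{refinement} consists of passing to a subsequence and conditioning on an event of probability $\delta^{o(1)}$. An entropy that is already defined is not changed by refinement. The next lemma is standard; compare \cite{DG}.

\begin{lemma}\label{unif}
Given countably many observables, there is a refinement on which all finite tuples of them are uniform.
\end{lemma}
\begin{proof}
Enumerate the tuples as $Z_1,Z_2,\dots$ and fix $m$. Discard the values of negligible probability and pigeonhole. This gives numbers $q_1,\dots,q_m$ and an event $\Omega_1$ of probability at least $(\log\frac1\delta)^{-O_m(1)}$, such that $\PP(Z_j=z)\in[q_j,2q_j]$ for each value $z$ attained on $\Omega_1$. Thus $Z_j$ has at most $1/q_j$ values on $\Omega_1$. As long as some fiber of some $Z_j$ has a nonempty remaining part of probability below $q_j\PP(\Omega_1)/2m$, delete that part. At most half of $\Omega_1$ is deleted in total. Let $m\to\infty$ slowly, and pass to a subsequence along which each $\log q_j/\log\delta$ converges.
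\end{proof}

Whenever new observables appear, we apply this lemma without comment. For families such as $([z]_u,W)$ it is enough to treat rational $u$. The entropy then exists for all real $u$ by sandwiching, and it is Lipschitz in $u$.

We write $h(Z|W)=h(Z,W)-h(W)$ and $I(Z;W)=h(Z)-h(Z|W)$, and similarly for $I(Z;W|X)$. We will use the following facts.

(E1) $h(Z)$ is the limit of the Shannon entropy of $Z$ divided by $\log\frac1\delta$. So the chain rule holds, and conditioning does not increase entropy.

(E2) We say that $W$ \emph{determines} $Z$, and write $Z\preceq W$, if each value of $W$ is compatible with $\delta^{-o(1)}$ values of $Z$. Then $h(Z|W)=0$. Observables that determine each other are \emph{equivalent}.

(E3) If $W$ and $(Z,W)$ are uniform, then on any fiber of $W$ the observable $Z$ is uniform, with entropy $h(Z|W)$.

(E4) If $\PP(Z=z\,|\,W=w)\le\delta^{u-o(1)}$ for all $z,w$, then $h(Z|W)\ge u$ on every refinement. Indeed, by (E3) we may assume that each fiber of $W$ in the refinement sees $\delta^{-h(Z|W)+o(1)}$ values of $Z$. The event we conditioned on then has probability at most $\delta^{u-h(Z|W)-o(1)}$.

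\begin{defn}
Let $r\in\{1,2\}$ and $\bD\in(0,1]^r$. A \emph{configuration of depth} $\bD$ consists of random $x\in\R$ and $\theta,c\in\R^r$ of size at most $\delta^{-o(1)}$, together with observables $P$ and $L$ such that, with $y=c+x\theta$,
\[
([x]_1,[y]_{\bD})\preceq P,\qquad ([\theta]_{\bD},[c]_{\bD})\preceq L .
\]
It is \emph{planar} if $r=1$ and $\bD=1$. Its \emph{profiles} are
\[
a(\alpha)=h([x]_\alpha|L)\quad(0\le\alpha\le1),\qquad b(\bb)=h([\theta]_{\bb}|P)\quad(0\le\bb\le\bD).
\]
\end{defn}

Here $P$ stands for the point $p=(x,y)$ and $L$ for the line $\ell=(\theta,c)$. The profiles are the branching functions of the points on a line and of the lines through a point. They vanish at the origin, and are nondecreasing and $1$-Lipschitz in each variable.

\section{Adding local incidence estimates}\label{secA}

Fix a configuration of depth $\bD$. Let $z_\alpha=c+[x]_\alpha\theta$. For $0\le\alpha\le1$ and $0\le\bg\le\bD$, define the \emph{frame}
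\[
\cF(\alpha,\bg)=\big([x]_\alpha,\ [\theta]_{\bg-\alpha},\ [z_\alpha]_{\bg}\big).
\]
It records a box of length $\delta^\alpha$ and thicknesses $\delta^{\gamma_\rho}$ that contains $p$ and is aligned with $\ell$. For $\alpha'\ge\alpha$ we have
\begin{equation}\label{ident}
z_{\alpha'}=z_\alpha+([x]_{\alpha'}-[x]_\alpha)\theta,\qquad y=z_\alpha+(x-[x]_\alpha)\theta .
\end{equation}
The factors multiplying $\theta$ are $O(\delta^\alpha)$. It follows that
\begin{equation}\label{frames}
\cF(\alpha,\bg)\preceq(L,[x]_\alpha),\qquad \cF(\alpha,\bg)\preceq(P,[\theta]_{\bg-\alpha}).
\end{equation}

Now fix a coordinate $\rho$ and $\eta>0$, with $\alpha\le\gamma_\rho\le D_\rho-\eta$. Put $\beta=\gamma_\rho-\alpha$, $\cF=\cF(\alpha,\bg)$, and
\begin{equation}\label{local}
\tilde x=\frac{x-[x]_\alpha}{\delta^\alpha},\qquad
\tilde\theta=\frac{\theta_\rho-[\theta_\rho]_\beta}{\delta^\beta},\qquad
\tilde c=\frac{z_{\alpha,\rho}-[z_{\alpha,\rho}]_{\gamma_\rho}}{\delta^{\gamma_\rho}},\qquad
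\tilde y=\tilde c+\tilde x\tilde\theta .
\end{equation}
Then
\begin{equation}\label{ytilde}
\delta^{\gamma_\rho}\tilde y=y_\rho-[z_{\alpha,\rho}]_{\gamma_\rho}-(x-[x]_\alpha)[\theta_\rho]_\beta .
\end{equation}
Let $\tilde P=([\tilde x]_\eta,[\tilde y]_\eta)$ and $\tilde L=([\tilde\theta]_\eta,[\tilde c]_\eta)$. On a fiber of $\cF$, these form a planar configuration at scale $\delta^\eta$. We write
\[
J_\eta(\alpha,\bg,\rho)=I(\tilde P;\tilde L\,|\,\cF).
\]
This is $\eta$ times the mutual information of that configuration.

The pair $(\cF,\tilde L)$ is equivalent to $\cF(\alpha,\bg+\eta e_\rho)$, and $\tilde P\preceq(P,\cF)$ by \eqref{ytilde}. So \eqref{frames} gives, for $0\le u\le\eta$,
\begin{equation}\label{profiles}
\begin{split}
h([\tilde x]_u|\tilde L,\cF)&\ge a(\alpha+u)-a(\alpha),\\
h([\tilde\theta]_u|\tilde P,\cF)&\ge b(\bb+ue_\rho)-b(\bb).
\end{split}
\end{equation}
Here $\bb$ is any vector with $0\le\bb\le\bD$, $\bb\ge\bg-\alpha$ and $\beta_\rho=\beta$.

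\begin{lemma}\label{add}
Let $0\le\alpha_0<\dots<\alpha_N=1$. Let $0\le\bg_0\le\dots\le\bg_m\le\bD$ satisfy $\bg_{l+1}=\bg_l+\eta e_{\rho(l)}$. For each $l<m$ choose any $i=i(l)$ with $\alpha_{i+1}=\alpha_i+\eta$ and $\alpha_i\le\gamma_{l,\rho(l)}$. Then
\[
\sum_{l<m}J_\eta(\alpha_{i(l)},\bg_l,\rho(l))\le I(P;L).
\]
\end{lemma}
\begin{proof}
Write $X_i=[x]_{\alpha_i}$, $\cF_{i,l}=\cF(\alpha_i,\bg_l)$ and $\cG_{i,l}=(\cF_{i,l},[\theta]_{\bg_{l+1}-\alpha_i})$. Then $\cF_{i,l}\preceq\cG_{i,l}\preceq\cF_{i,l+1}$. Define
\[
w_{i,l}=h(\cF_{i,l+1}|\cG_{i,l}),\qquad E_{i,l}=h(X_{i+1}|\cF_{i,l})-h(X_{i+1}|\cF_{i,l+1})\ge0 .
\]

\smallskip\noindent Step 1. We show that $w_{i,l}\le E_{i,l}+w_{i+1,l}$ for all $i<N$. By the chain rule,
\[
w_{i,l}=I(\cF_{i,l+1};X_{i+1}|\cG_{i,l})+h(\cF_{i,l+1}|\cG_{i,l},X_{i+1}).
\]
The first term is at most $E_{i,l}$. By \eqref{ident} we have $\cF_{i,l+1}\preceq(\cG_{i,l},\cF_{i+1,l+1})$ and $\cG_{i+1,l}\preceq(\cG_{i,l},X_{i+1})$. So the second term is at most $w_{i+1,l}$.

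\smallskip\noindent Step 2. We show that the $l$-th summand $J$ is at most $E_{i,l}+w_{i+1,l}$, where $i=i(l)$. Given $\cF_{i,l}$, the observables $[\tilde x]_\eta$ and $X_{i+1}$ are equivalent. Hence
\[
J\le E_{i,l}+h([\tilde y]_\eta|\cF_{i,l},X_{i+1}).
\]
Since $\bg_{l+1}-\alpha_{i+1}\le\bg_l-\alpha_i$, we have $\cG_{i+1,l}\preceq(\cF_{i,l},X_{i+1})$. In \eqref{ytilde} we may replace $(x,y_\rho)$ by $(X_{i+1},z_{\alpha_{i+1},\rho})$, with an error $O(\delta^{\gamma_\rho+\eta})$. Thus $[\tilde y]_\eta\preceq(\cF_{i,l},\cF_{i+1,l+1})$, and the claim follows.

\smallskip\noindent Step 3. By the first two steps, the $l$-th summand is at most $w_{N,l}+\sum_{i<N}E_{i,l}$. This bound does not depend on $i(l)$. The frame $\cF_{N,l}$ is equivalent to $([x]_1,[y]_{\bg_l})$, so
\[
\sum_lw_{N,l}\le h([y]_{\bD}|[x]_1).
\]
The sum of $E_{i,l}$ over $l$ telescopes, and by \eqref{frames} it is at most $I(X_{i+1};L|X_i)$. Summing over $i$ gives at most $I([x]_1;L)$. Finally, $[y]_{\bD}\preceq(L,[x]_1)$, so
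\[
I([x]_1;L)+h([y]_{\bD}|[x]_1)=I([x]_1,[y]_{\bD};L)\le I(P;L).\qedhere
\]
\end{proof}

\section{Planar estimates and sumsets of scales}\label{secS}

For $\sigma_1,\sigma_2\ge0$, let $\psi(\sigma_1,\sigma_2)=\min\{1,\sigma_1+\sigma_2\}$ if both are positive, and $\psi(\sigma_1,\sigma_2)=0$ otherwise. The following is the form in which we use Theorem \ref{RW}.

\begin{prop}\label{planar}
Let $\sigma_1,\sigma_2\in(0,1]$ and $0\le\sqrt\zeta<\min\{\sigma_1,\sigma_2\}$. If a planar configuration has $a(u)\ge\sigma_1u-\zeta$ and $b(u)\ge\sigma_2u-\zeta$ on $[0,1]$, then
\[
I(P;L)\ge\psi(\sigma_1,\sigma_2)-4\sqrt\zeta .
\]
\end{prop}
\begin{proof}
Assume first that $\zeta=0$. Let $I_*$ be the infimum of $I(P;L)$ over all configurations satisfying the hypotheses, and consider one of them. Replacing $P$ by $[p]_1$ and $L$ by $[\ell]_1$ preserves the hypotheses and does not increase $I(P;L)$. For the same reason, $([p]_u,[\ell]_u)$ satisfies the hypotheses at scale $\delta^u$. Therefore
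\[
h([p]_u)=I([p]_u;[\ell]_u)+h([p]_u|[\ell]_u)\ge(I_*+\sigma_1)u .
\]
We may refine and change coordinates affinely so that everything lies in the unit square. By uniformity, the values of $P$ form a $(\delta,I_*+\sigma_1,\delta^{-o(1)})$-set. The values of $L$ compatible with each of them form a $(\delta,\sigma_2,\delta^{-o(1)})$-set of size $\delta^{-h(L|P)+o(1)}$. Pass to subsets of equal size and apply Theorem \ref{RW}. We get
\[
I(P;L)=h(L)-h(L|P)\ge\min\Big\{I_*+\sigma_1,\ \frac{I_*+\sigma_1+\sigma_2}2,\ 1\Big\}.
\]
Taking the infimum on the left gives $I_*\ge\min\{\sigma_1+\sigma_2,1\}$.

For $\zeta>0$ we may assume $4\sqrt\zeta<1$. Let $\alpha$ minimize $a(u)-(\sigma_1-\sqrt\zeta)u$, and let $\beta$ minimize $b(u)-(\sigma_2-\sqrt\zeta)u$. Then $\alpha,\beta\le\sqrt\zeta$. Put $\eta=1-\alpha-\beta$. By \eqref{profiles}, the first case applies in the frame $\cF(\alpha,\alpha+\beta)$, with exponents $\sigma_i-\sqrt\zeta$. Lemma \ref{add} with a single step gives
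\[
I(P;L)\ge J_\eta(\alpha,\alpha+\beta,1)\ge\eta\,\psi(\sigma_1-\sqrt\zeta,\sigma_2-\sqrt\zeta).\qedhere
\]
\end{proof}

For measurable $A,B:[0,1]\to[0,1]$, define
\[
A\star B(\gamma)=\operatorname*{ess\,sup}_{0<\alpha<\gamma}\psi\big(A(\alpha),B(\gamma-\alpha)\big).
\]
The next lemma is a fractional form of Mann's theorem on the Schnirelmann density of sumsets \cite{Mann}. The quickest proof here is to test Proposition \ref{planar} on sets defined by their binary digits.

\begin{lemma}\label{mann}
Let $\sigma_1,\sigma_2>0$. If $\int_0^uA\ge\sigma_1u$ and $\int_0^uB\ge\sigma_2u$ for all $u\le1$, then $\int_0^1A\star B\ge\psi(\sigma_1,\sigma_2)$.
\end{lemma}
\begin{proof}
Step 1. Let $U,V\subset[0,1]$ be finite unions of intervals with $|U\cap[0,u]|\ge\sigma_1u-\zeta$ and $|V\cap[0,u]|\ge\sigma_2u-\zeta$, where $\zeta$ is small. Let $W=(U+V)\cap[0,1]$. We claim that
\begin{equation}\label{sets}
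|W|\ge\psi(\sigma_1,\sigma_2)-4\sqrt\zeta .
\end{equation}
Let $\delta=2^{-n}$, and let $\mathcal D(U)$ be the set of sums of distinct powers $2^{-j}$ with $j/n\in U$. Choose $x\in\mathcal D(U)$, $\theta\in\mathcal D(V)$ and $c\in\mathcal D(W)$ uniformly and independently. Let $P=[p]_1$ and $L=[\ell]_1$. Then $a(u)=|U\cap[0,u]|$.

Multiply $x$ and $\theta$ one block of consecutive digits at a time. This shows that $y$ is within $O(\delta)$ of a sum of $O(1)$ elements of $\mathcal D(W)$. Since $\mathcal D(W)$ is a generalized arithmetic progression of bounded rank, $h([y]_1)\le|W|$. Hence
\[
I(P;L)=h(P)-a(1)\le|W|.
\]
Also $h([y]_1|x,\theta)=|W|$, so $h([\theta]_u,P)\ge h([\theta]_u)+h(x)+|W|$. This gives $b(u)\ge|V\cap[0,u]|$. Now \eqref{sets} follows from Proposition \ref{planar}.

\smallskip\noindent Step 2. Choose a compact set $C\subset(0,1)$ of measure at least $1-\zeta/2$ such that $A|_C$ and $B|_C$ are continuous, and $A,B$ are approximately continuous at each point of $C$. For $0\le i<N$, let $A_i$ be the maximum of $(A-\zeta/2)_+1_C$ on $[\frac iN,\frac{i+1}N]$. Define $B_i$ in the same way. Step 1 applies to
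\[
U=\bigcup_i\Big[\frac iN,\frac{i+A_i}N\Big),\qquad V=\bigcup_i\Big[\frac iN,\frac{i+B_i}N\Big).
\]
For $\gamma\in[\frac lN,\frac{l+1}N)$, let $f_N(\gamma)$ be the maximum of $\psi(A_i,B_j)$ over $i+j\in\{l-1,l\}$. Then $|W|\le\int_0^1f_N$.

We claim that $\limsup f_N(\gamma)\le A\star B(\gamma)$. Consider a subsequence along which $f_N(\gamma)$ is positive and tends to the upper limit. By compactness we may assume that the corresponding cells converge to points $\alpha,\beta\in C$ with $\alpha+\beta=\gamma$. Eventually $A_i\le A(\alpha)-\zeta/4$ and $B_j\le B(\beta)-\zeta/4$. By approximate continuity, the inequalities $A(\alpha+u)\ge A_i$ and $B(\beta-u)\ge B_j$ then hold together for a set of $u$ of positive measure. This proves the claim. Apply Fatou's lemma to $1-f_N$, and let $\zeta\to0$.
\end{proof}

We also need a version with no hypothesis on $B$.

\begin{lemma}\label{row}
Let $0<\sqrt\zeta<s<1$, and suppose $\int_0^uA\ge su-\zeta$ for all $u\le1$. Let $D\le1$ and $g(u)=\int_0^uB$, and let $\omega$ be the largest $u\le D$ with $g(u)=0$. Then there is $\tau\in[\omega,D]$ such that
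\[
\int_\omega^DA\star B\ge g(\tau)+s(\tau-\omega)+(D-\tau)-2\sqrt\zeta .
\]
\end{lemma}
\begin{proof}
Let $s'=s-\sqrt\zeta$, and let $\alpha$ minimize $\int_0^uA-s'u$. Then $\alpha\le\sqrt\zeta$. Replace $A$ by $A(\alpha+\cdot)$, extended by $1$. This increases $\int_\omega^DA\star B$ by at most $\alpha$, and now $\int_0^uA\ge s'u$ for all $u$.

For $1\le l\le N$, let $\sigma_l=(1-s')l/N$ and let $u_l$ minimize $g(u)-\sigma_lu$ on $[\omega,D]$. We take $u_N=\tau$ independent of $N$, and put $u_{N+1}=D$. The $u_l$ are nondecreasing. On $[u_l,u_{l+1}]$ we have $g(u)-g(u_l)\ge\sigma_l(u-u_l)$. So Lemma \ref{mann}, rescaled, gives
\[
\int_{u_l}^{u_{l+1}}A\star B\ge(s'+\sigma_l)(u_{l+1}-u_l).
\]
For $l<N$ we have $g(u_{l+1})-g(u_l)\le\sigma_{l+1}(u_{l+1}-u_l)$. Summing over $l$,
\[
\int_\omega^DA\star B\ge g(\tau)-g(u_1)+s'(\tau-u_1)+(D-\tau)-\frac1N .
\]
Since $g(u_1)\le1/N$ and $g>0$ on $(\omega,D]$, we have $u_1\to\omega$ as $N\to\infty$.
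\end{proof}

\section{Reduction to an extremal plank}\label{secK}

Suppose Theorem \ref{main} fails for some $\epsilon$. Then there are counterexamples along a sequence $\delta\to0$ with $\upsilon=o(1)$, and we may assume $M=\delta^{-m+o(1)}$.

Choose $T\in\cT$ uniformly, and then a cube of $Y(T)$ uniformly. Let $\ell$ be the core line of $T$, and let $p$ be a point of $\ell$ within $O(\delta)$ of the cube. Put $P=[p]_1$ and $L=\ell$. By (E4), on every refinement,
\begin{equation}\label{hyp}
h([x]_\alpha|L)\ge s\alpha\quad(0\le\alpha\le1),\qquad h(P|L)\ge m .
\end{equation}
The union in \eqref{maineq} has at least $\delta^{-h(P)+o(1)}$ cubes, and $h(P)=I(P;L)+h(P|L)$. So we reach a contradiction if we find a refinement with
\begin{equation}\label{goal}
I(P;L)\ge s+t .
\end{equation}
Write $\nu=t-s$. Our assumption on $s$ and $t$ says that $s\le\nu\le1-s$.

Consider a refinement together with an observable $K$ which is a function of $\ell$, and whose values are $\delta^{\beta_1+o(1)}\times\delta^{\beta_2+o(1)}$ planks containing $\ell$. Here $0\le\beta_1\le\beta_2\le1$. We call it \emph{admissible} if
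\[
h(K|P)\le\nu\beta_1 .
\]
A constant $K$ is admissible, with $\beta_1=\beta_2=0$.

We fix an admissible choice for which $\beta_1+\beta_2$ is maximal. It exists by a diagonal argument. Take admissible choices approaching the supremum, with convergent exponents and entropies. From the $j$-th one select a scale $\delta_j$ so small that all its $o(1)$ terms are below $1/j$. These scales form an admissible choice.

The plank hypothesis and (E4) give $h(K)\ge t(\beta_1+\beta_2)$. So
\[
I(P;K)=h(K)-h(K|P)\ge s\beta_1+t\beta_2 .
\]
Put $D_\rho=1-\beta_\rho$, so that $D_1\ge D_2$. Since $I(P;L)=I(P;K)+I(P;L|K)$, inequality \eqref{goal} will follow from
\begin{equation}\label{inner}
I(P;L|K)\ge sD_1+tD_2 .
\end{equation}

Let the plank $K$ have center $(\theta_K,c_K)$. Let $\Lambda_K$ be a linear map taking $[-1,1]^2$ onto its rectangle, with $e_1$ going along the long side. From now on we use the coordinates given by
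\[
(x,y)\mapsto\big(x,\ \Lambda_K^{-1}(y-c_K-x\theta_K)\big),
\]
and we keep the letters $\theta,c,y$. The observables $P$ and $L$ are unchanged. Thus $(P,K)$ determines $[x]_1$ and $[y]_{\bD}$.

Since $c=y-x\theta$, the triple $(P,K,[\theta_\rho]_u)$ determines $[c_\rho]_u$ for $u\le D_\rho$. We can subdivide $K$ according to $([\theta]_u,[c]_u)$, or according to $([\theta_1]_u,[c_1]_u)$. The new planks have exponents $\beta_1+u,\beta_2+u$ in the first case, and $\beta_1+u,\beta_2$ in the second. Maximality therefore gives
\begin{equation}\label{max}
h([\theta]_u|P,K)>\nu u,\qquad h([\theta_1]_u|P,K)>0\qquad(0<u\le D_2).
\end{equation}

If $D_1=0$, then \eqref{inner} is trivial. If $D_2=0<D_1$, the second subdivision gives $h([\theta_1]_u|P,K)>\nu u$ for $0<u\le D_1$. Apply Proposition \ref{planar} to $(x,\theta_1,c_1)$ on a fiber of $K$, at scale $\delta^{D_1}$. It gives $I(P;L|K)\ge tD_1$, which implies \eqref{inner}. We assume from now on that $D_2>0$.

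Refine so that all observables considered so far are uniform. Let $(p^*,\ell^*)$ be a conditionally independent copy of $(p,\ell)$ given $(P,K)$. Thus $\ell^*=(\theta^*,c^*)$ is a second line through the cube $P$, in the same plank. The plane spanned by the two directions is described by the slope
\[
\lambda=\frac{\theta_2^*-\theta_2}{\theta_1^*-\theta_1},
\]
which we set to $0$ if the denominator vanishes. Next take a conditionally independent copy of all these data given $\ell$. It consists of a second point $p'=(x',y')$ on $\ell$, its cube $P'$, a line $(\theta^\dagger,c^\dagger)$ through $P'$, and a slope $\lambda'$.

\begin{lemma}\label{turn}
With probability $1-o(1)$, each of the numbers
\[
|x-x'|,\qquad|\theta_1^*-\theta_1|,\qquad|\theta_1^\dagger-\theta_1|,\qquad|\lambda-\lambda'|
\]
is at least $\delta^{o(1)}$.
\end{lemma}
\begin{proof}
It suffices to show that, for each fixed rational $v\in(0,D_2]$, each number is at most $\delta^v$ with probability $o(1)$. For the first three, this follows from \eqref{hyp}, \eqref{max} and (E3).

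Suppose that $\PP(|\lambda-\lambda'|\le\delta^v)\ge q>0$ along a subsequence. Freezing the value of $\lambda'$ for each line, we find a function $\lambda_0=\lambda_0(\ell)$ with $\PP(|\lambda-\lambda_0|\le\delta^v)\ge q$.

Take two copies $\theta^*,\theta^{**}$ of $\theta$ that are conditionally independent of each other and of $(p,\ell)$, given $(P,K)$. By Cauchy--Schwarz, with probability at least $q^2$ the chords from $\theta$ to both of them have slope within $\delta^v$ of $\lambda_0$. With probability $1-o(1)$, the three first coordinates are $\delta^{o(1)}$-separated. We may now freeze $\theta^*$ and $\theta^{**}$ as functions of $(P,K)$, so that both properties hold for a set of $(p,\ell)$ of probability at least $q^2/2$. Refine to this set.

Now $|\lambda_0|\le\delta^{-o(1)}$, and the three numbers
\[
\theta_2-\lambda_0\theta_1,\qquad\theta_2^*-\lambda_0\theta_1^*,\qquad\theta_2^{**}-\lambda_0\theta_1^{**}
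\]
agree up to $O(\delta^v)$. Hence $(P,K)$ determines $\mu=[\lambda_0]_v$ and $[\theta_2-\mu\theta_1]_v$. As $v\le D_2$, it also determines $[c_2-\mu c_1]_v$.

These three quantities are functions of $\ell$. Together with $K$, they confine both $\theta$ and $c$ to translates of a parallelogram with edges comparable to $(1,\mu)$ and $(0,\delta^v)$. The image of this parallelogram under $\Lambda_K$ lies in a $\delta^{\beta_1+o(1)}\times\delta^{\beta_2+v+o(1)}$ rectangle. We obtain a plank $K'$ with exponents $\beta_1,\beta_2+v$ and with $h(K'|P)\le h(K|P)$. This contradicts maximality.
\end{proof}

We refine to the event in Lemma \ref{turn}. The pairs $(p,\ell)$, $(p^*,\ell^*)$ and $(p',\ell)$ had the same law before this refinement, so their entropies still agree. In particular, $p$ and $p'$ play symmetric roles.

\section{Proof of Theorem \ref{main}}\label{secM}

It remains to prove \eqref{inner} when $D_2>0$. Fix a small $\kappa>0$ and put $S=D_2-\kappa$.

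\medskip\noindent Step 1. Adapted coordinates.

We restrict to a fiber of
\[
Z=\big(K,\ [x]_\kappa,\ [x']_\kappa,\ [\theta]_\kappa,\ [\theta^*]_\kappa,\ [\theta^\dagger]_\kappa\big).
\]
Since $h(Z|K)\le8\kappa$, conditioning on $Z$ instead of $K$ lowers any entropy by at most $8\kappa$, and raises any mutual information by at most $8\kappa$. In the rest of the proof, entropies refer to this fiber. We will show that
\begin{equation}\label{fiber}
I(P;L)\ge sD_1+tS-O(\sqrt\kappa),
\end{equation}
possibly after interchanging $p$ and $p'$. Letting $\kappa\to0$ then gives \eqref{inner}.

Recompute $\lambda$ and $\lambda'$ from the rounded directions. They change by at most $\delta^{\kappa-o(1)}$ and become constants. They satisfy $|\lambda|,|\lambda'|\le\delta^{-o(1)}$ and $|\lambda-\lambda'|\ge\delta^{o(1)}$. For $v\in\R^2$ write
\[
\bar v=(v_1,\ v_2-\lambda v_1).
\]
Because $D_1\ge D_2$, the data $(x,\bar\theta,\bar c,P,L)$ form a configuration of depth $\bD$. All frames below refer to it, and we call its profiles $a$ and $b$. By the choice of $\lambda$,
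\begin{equation}\label{flat}
|\bar\theta_2^*-\bar\theta_2|\le\delta^{\kappa-o(1)} .
\end{equation}
We also use
\[
a^*(\alpha)=h([x]_\alpha|\ell^*),\qquad b'(\beta_1,\beta_2)=h\big([\theta_1]_{\beta_1},[\theta_2-\lambda'\theta_1]_{\beta_2}\,\big|\,P'\big).
\]
By \eqref{hyp} and \eqref{max},
\begin{equation}\label{frost}
a(u),\,a^*(u)\ge su-8\kappa\quad(u\le1),\qquad b(u,u),\,b'(u,u)\ge\nu u-8\kappa\quad(u\le D_2).
\end{equation}

Let $A$ and $A^*$ be the derivatives of $a$ and $a^*$. By the theorems of Rademacher and Fubini, there is $\xi\in(0,\kappa/2)$ such that $b$ and $b'$ are differentiable at $(\beta,\beta+\xi)$ for almost every $\beta\in[0,S]$. For $\rho=1,2$ let
\[
B_\rho(\beta)=\partial_\rho b(\beta,\beta+\xi)\quad(\beta\le S),\qquad B_\rho(\beta)=0\quad(\beta>S),\qquad g_\rho(u)=\int_0^uB_\rho .
\]
Define $B'_\rho$ and $g'_\rho$ in the same way from $b'$. (Primes always refer to the point $p'$.) Then
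\begin{equation}\label{total}
g_1(u)+g_2(u)\ge\nu u-9\kappa,\qquad g'_1(u)+g'_2(u)\ge\nu u-9\kappa\qquad(u\le S).
\end{equation}
Interchanging $p$ and $p'$ if necessary, we may assume that
\begin{equation}\label{swap}
g_2(u)=0\ \Longrightarrow\ g_2'(u)=0\qquad(u\le S).
\end{equation}
Indeed, the two zero sets are initial intervals, so one contains the other.

\medskip\noindent Step 2. The densities $\chi_1$ and $\chi_2$.

Let $\eta=1/N<\xi$ and $\alpha_i=i\eta$. We build a chain of thickness vectors starting at $(0,\xi)$. For $j=0,1,\dots$ we make the following two steps.
\begin{itemize}
\item If $(j+1)\eta\le S$, raise the second coordinate from $j\eta+\xi$ to $(j+1)\eta+\xi$.
\item Then, if $(j+1)\eta\le D_1$, raise the first coordinate from $j\eta$ to $(j+1)\eta$.
\end{itemize}
If the $j$-th step in coordinate $\rho$ starts at $\bg$, put
\[
\chi_{\rho,N}(\gamma)=\eta^{-1}\max_{0\le i\le j}J_\eta(\alpha_i,\bg,\rho),\qquad j\eta\le\gamma<(j+1)\eta .
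\]
Put $\chi_{\rho,N}=0$ elsewhere, and let $\chi_\rho=\liminf_N\chi_{\rho,N}$. Lemma \ref{add} and Fatou's lemma give
\begin{equation}\label{chi}
I(P;L)\ge\int_0^{D_1}\chi_1+\int_0^S\chi_2 .
\end{equation}
In the next three steps we bound $\chi_\rho(\gamma)$ from below by choosing $i$ in three different ways. Throughout, $j=\lfloor\gamma/\eta\rfloor$, and $\gamma<D_1$ if $\rho=1$, while $\gamma<S$ if $\rho=2$.

\medskip\noindent Step 3. The planar estimate. We claim that
\begin{equation}\label{b1}
\chi_\rho\ge A\star B_\rho,\qquad\rho=1,2 .
\end{equation}
Let $0<\alpha<\gamma$ and $\beta=\gamma-\alpha<S$. Assume that $a$ is differentiable at $\alpha$ and that $b$ is differentiable at $(\beta,\beta+\xi)$. Take $i=\lfloor\alpha/\eta\rfloor$ and $\beta_0=(j-i)\eta$.

We use \eqref{profiles}, with $\bb=(\beta_0,\beta_0+\xi+\eta)$ if $\rho=1$ and with $\bb=(\beta_0,\beta_0+\xi)$ if $\rho=2$. All arguments of $a$ and $b$ that occur are within $O(\eta)$ of the two points of differentiability. So the local planar configuration has profiles at least $A(\alpha)u-\zeta_N$ and $B_\rho(\beta)u-\zeta_N$, where $\zeta_N\to0$. Proposition \ref{planar} gives $\chi_\rho(\gamma)\ge\psi(A(\alpha),B_\rho(\beta))$. Since $B_\rho=0$ beyond $S$, this proves \eqref{b1}.

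\medskip\noindent Step 4. The second line. We claim that
\begin{equation}\label{b2}
\chi_1\ge A^*\quad\text{almost everywhere on }[0,D_1].
\end{equation}
Take $i=j$ and $\alpha=j\eta$. The step starts at $\bg=(\alpha,\gamma_2)$, where $\gamma_2\le D_2$ and $\gamma_2<\alpha+\kappa$. Let $\cF=\cF(\alpha,\bg)$. The local slope $\tilde\theta$ is constant up to $\delta^\kappa$, given $\cF$. So $[\tilde c]_\eta$ is determined by $(\tilde P,\cF)$ as well as by $\tilde L$. Therefore
\[
J_\eta(\alpha,\bg,1)\ge h([\tilde c]_\eta|\cF).
\]

Write $z=\bar c+[x]_\alpha\bar\theta$ and $z^*=\bar c^*+[x]_\alpha\bar\theta^*$. Since $\ell^*$ passes through $P$,
\begin{equation}\label{second}
z_\rho-z^*_\rho=(x-[x]_\alpha)(\bar\theta^*_\rho-\bar\theta_\rho)+O(\delta^{D_\rho-o(1)}),\qquad\rho=1,2 .
\end{equation}
Let $W=(\ell^*,[x]_\alpha)$. It determines $z^*$ exactly. By \eqref{second} and \eqref{flat}, it determines $[z]_{\bg}$. Also $[\bar\theta]_{\bg-\alpha}$ takes only $\delta^{-o(1)}$ values, because $\bg-\alpha\le(\kappa,\kappa)$. Thus $\cF\preceq W$.

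The factor $\theta_1^*-\theta_1$ in \eqref{second} is constant up to $O(\delta^\kappa)$ and has size at least $\delta^{o(1)}$. So $W$ and $[z_1]_{\alpha+\eta}$ determine $[x]_{\alpha+\eta}$. We conclude that
\[
J_\eta(\alpha,\bg,1)\ge h([z_1]_{\alpha+\eta}|W)\ge a^*(\alpha+\eta)-a^*(\alpha).
\]
This gives \eqref{b2} at each point where $a^*$ is differentiable.

\medskip\noindent Step 5. The second point. We claim that
\begin{equation}\label{b3}
\chi_2(\gamma)\ge B'_1(\gamma+\xi)\quad\text{for almost every }\gamma\in[0,S-\xi].
\end{equation}
Take $i=0$ and $u=j\eta+\xi$. The step starts at $\bg=(j\eta,u)$. Let $\cF=\cF(0,\bg)$. This time $\tilde x$ is constant up to $\delta^\kappa$, given $\cF$. So $[\tilde y]_\eta$ is determined by $(\tilde L,\cF)$ as well as by $\tilde P$. Given $\cF$, it is equivalent to $[\sigma]_{u+\eta}$, where
\[
\sigma=\bar c_2+[x]_\kappa\bar\theta_2 .
\]
Therefore $J_\eta(0,\bg,2)\ge h([\sigma]_{u+\eta}|\cF)$.

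Now let $W=(P',[\theta_1]_u,[\theta_2-\lambda'\theta_1]_{u+\xi})$. It determines $[\theta]_u$. As $c=y'-x'\theta$ and $u\le D_2$, it also determines $[c]_u$. Thus $\cF\preceq W$. We have
\[
\sigma=\bar y'_2+([x]_\kappa-x')(\theta_2-\lambda'\theta_1)+([x]_\kappa-x')(\lambda'-\lambda)\,\theta_1 .
\]
Since $u+\eta\le u+\xi\le D_2$, the observable $W$ determines the first two terms, and also $x'$, at scale $\delta^{u+\eta}$. By Lemma \ref{turn}, the coefficient of $\theta_1$ in the last term has size at least $\delta^{o(1)}$. So $W$ and $[\sigma]_{u+\eta}$ determine $[\theta_1]_{u+\eta}$. We conclude that
\[
J_\eta(0,\bg,2)\ge h([\theta_1]_{u+\eta}|W)=b'(u+\eta,u+\xi)-b'(u,u+\xi).
\]
This gives \eqref{b3} whenever $b'$ is differentiable at $(\gamma+\xi,\gamma+2\xi)$.

\medskip\noindent Step 6. Conclusion.

Put $S_1=D_1$ and $S_2=S$. Let $\omega_\rho$ be the largest $u\le S_\rho$ with $g_\rho(u)=0$. By \eqref{b1}, \eqref{frost} and Lemma \ref{row}, there are $\tau_\rho\in[\omega_\rho,S_\rho]$ with
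\[
\int_{\omega_\rho}^{S_\rho}\chi_\rho\ge g_\rho(\tau_\rho)+s(\tau_\rho-\omega_\rho)+(S_\rho-\tau_\rho)-O(\sqrt\kappa).
\]

On the initial intervals $[0,\omega_\rho]$ the planar estimate gives nothing, and we use Steps 4 and 5 instead. By \eqref{b2} and \eqref{frost},
\[
\int_0^{\omega_1}\chi_1\ge a^*(\omega_1)\ge s\omega_1-8\kappa .
\]
By \eqref{swap} we have $g'_2(\omega_2)=0$. So \eqref{b3} and \eqref{total} give
\[
\int_0^{\omega_2}\chi_2\ge g'_1(\omega_2)-\xi\ge\nu\omega_2-10\kappa\ge s\omega_2-10\kappa .
\]
The last inequality is where $t\ge2s$ is used. For both values of $\rho$ we now have
\[
\int_0^{S_\rho}\chi_\rho\ge g_\rho(\tau_\rho)+sS_\rho+(1-s)(S_\rho-\tau_\rho)-O(\sqrt\kappa).
\]

Let $\tau=\min\{\tau_1,\tau_2\}\le S$. By \eqref{total}, $g_1(\tau_1)+g_2(\tau_2)\ge\nu\tau-9\kappa$. One of the two nonnegative numbers $S_\rho-\tau_\rho$ is at least $S-\tau$, and $1-s\ge\nu$. So \eqref{chi} gives
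\[
I(P;L)\ge\nu\tau+s(D_1+S)+\nu(S-\tau)-O(\sqrt\kappa)=sD_1+tS-O(\sqrt\kappa).
\]
This is \eqref{fiber}, and the proof of Theorem \ref{main} is complete.\qed

\section{Proof of Theorem \ref{furst}}\label{secF}

\noindent\textbf{The lower bound.} Let $0<s'<s$ and $v>\dim_HF$. We write $\mathcal H^{s'}_\infty$ for Hausdorff content. By countable subadditivity, and after dilating $F$, there are $q>0$ and a set $\Theta\subset[-1,1]^2$ of positive outer measure with the following property. For each $\theta\in\Theta$ there is a line $\ell_\theta=(\theta,c)$ with $c\in[-1,1]^2$ and
\[
\mathcal H^{s'}_\infty\big(F\cap\ell_\theta\cap\{|x|\le1\}\big)\ge q .
\]

Let $j_0$ be large. Cover $F$ by dyadic cubes of side at most $2^{-j_0}$, using at most $2^{jv}$ cubes of side $2^{-j}$. Let $F_j$ be the union of the cubes of side $2^{-j}$. By two applications of subadditivity, there is $j\ge j_0$ such that
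\[
\mathcal H^{s'}_\infty\big(F_j\cap\ell_\theta\cap\{|x|\le1\}\big)\gtrsim j^{-2}
\]
for a set of $\theta$ of outer measure $\gtrsim j^{-2}$.

Put $\delta=2^{-j}$ and choose $\gtrsim j^{-2}\delta^{-2}$ such slopes that are $\delta$-separated. A $d_1\times d_2$ plank contains $O(d_1d_2\delta^{-2})$ of the corresponding tubes. So the plank hypothesis holds with $t=1$.

We use the discrete Frostman lemma from \cite{FO}: a bounded set of $s'$-dimensional content $q'$ contains $\gtrsim q'\delta^{-s'}$ points that are $\delta$-separated, with $O((r/\delta)^{s'})$ of them in each ball of radius $r\ge\delta$. It provides, for each tube, a $(\delta,s',O(j^2))$-set of $\gtrsim j^{-2}\delta^{-s'}$ cubes of $F_j$. Apply Theorem \ref{main} with $t=1$ and with $\min\{s',\frac12\}$ in place of $s$. Letting $j_0\to\infty$, we find
\[
v\ge1+\min\{s',\tfrac12\}+s' .
\]
Now let $s'\to s$ and $v\to\dim_HF$.

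\medskip
\noindent\textbf{Sharpness.} We use a product of two copies of a variant of Wolff's planar example \cite{W99}. Let $0<s<1$ and $q_0=2$. Choose integers $M_l,N_l$, with product $q_l=M_lN_l$, growing so fast that $q_{l-1}=q_l^{o(1)}$, and with $N_l/M_l=q_l^{s+o(1)}$. Here $o(1)$ refers to $l\to\infty$. Put $\epsilon_l=1/q_{l-1}$.

For $\theta\in[0,1)$ write $\lfloor q_l\theta\rfloor=j_lN_l+k_l$ with $0\le k_l<N_l$, and define
\[
c(\theta)=\sum_{l\ge1}\epsilon_l\frac{k_l}{N_l},\qquad X_l=\Big\{x\in[1,2]:\ \frac{N_lx}{x+\epsilon_lM_l}\in\Z\Big\}.
\]
Consecutive points of $X_l$ are at distance $\sim\epsilon_lM_l/N_l=q_l^{-s+o(1)}$. Let $X$ be the set of points that lie within $1/q_l$ of $X_l$ for all $l$. The mass distribution principle gives $\dim_HX\ge s$; see \cite[Example 4.6]{Fal}.

For $x\in X_l$ we have
\[
x\theta+\epsilon_l\frac{k_l}{N_l}=\frac{x/M_l+\epsilon_l}{N_l}\Big(j_l\frac{N_lx}{x+\epsilon_lM_l}+k_l\Big)+O(1/q_l).
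\]
The expression in parentheses is an integer of size $O(N_l/\epsilon_l)$. The earlier terms of $c(\theta)$ take $q_l^{o(1)}$ values, and the later ones add up to $O(1/q_l)$. So for each $x\in X_l$, the numbers $c(\theta)+x\theta$ are covered by $N_lq_l^{o(1)}=q_l^{\frac{1+s}2+o(1)}$ intervals of length $1/q_l$. It follows that
\[
F=\big\{(x,\ c(\theta_1)+x\theta_1,\ c(\theta_2)+x\theta_2):\ x\in X,\ \theta_1,\theta_2\in[0,1)\big\}
\]
is covered by $q_l^{1+2s+o(1)}$ cubes of side $1/q_l$. Thus $\dim_HF\le1+2s$. A finite union of rotated copies of $F$ is an $s$-Furstenberg set.\qed

\end{document}
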